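\documentclass[10pt,conference,compsocconf,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\hash}{\mathtt{hash}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\wt}{\mathrm{wt}}

\begin{document}

\title{Document Exchange and Codes for Insertions and Deletions\\ with Gilbert--Varshamov Redundancy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give polynomial-time decodable binary codes that correct a $\delta$ fraction of adversarial insertions, deletions and substitutions at rate
\[1-2\delta\log\tfrac1\delta-O\big(\delta(\log\log\tfrac1\delta)^2\big).\]
The leading term is that of the Gilbert--Varshamov bound, which is the best known even for inefficient codes. A constant smaller than $2$ would improve on that bound for ordinary binary codes as well. The best previous efficient codes, due to Haeupler and to Cheng, Jin, Li and Wu, have rate $1-O(\delta\log^2\frac1\delta)$.

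Our codes are described by a randomly sampled table of polynomial size. The encoder draws one of exponentially many seeds. For every message, all but a constant number of seeds give a codeword that is decoded correctly under every error pattern, so nothing needs to be hidden from the adversary.

The codes come from a document exchange scheme with the same redundancy. Its summary is a deterministic function of the file. For all but an exponentially small fraction of files $F$, it allows recovery of $F$ from every $F'$ with $ED(F,F')\le\delta n$.
\end{abstract}

\section{Introduction}

This paper shows that, for a small constant fraction of edits, polynomial-time algorithms can reach the leading term of the best known existential bound on redundancy.

In the document exchange problem a sender holds an $n$-bit file $F$ and a receiver holds a file $F'$ at edit distance at most $k$ from it. The sender transmits one short summary, from which the receiver must compute $F$. Orlitsky~\cite{Orl91} showed that $\Theta(k\log\frac nk)$ bits are needed and suffice when running time is ignored. If a summary works for all $F'$ at once, then appending a protected copy of it to $F$ gives an error correcting code for insertions and deletions.

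The benchmark for both problems is the greedy argument of Gilbert and Varshamov, applied to edits by Levenshtein~\cite{Lev66}. For $k=\delta n$ a string is within distance $2k$ of at most $2^{2k\log(1/\delta)+O(k)}$ others, so $2k\log\frac1\delta+O(k)$ redundant bits suffice. No smaller leading constant is known for constant $\delta$. Indeed, a code for $k$ edits has Hamming distance above $2k$, so a smaller constant would give binary codes asymptotically better than the Gilbert--Varshamov bound.

Efficient schemes have stayed well short of this benchmark. Following work of Irmak, Mihaylov and Suel~\cite{IMS05} and of Belazzougui and Zhang~\cite{BZ16}, Haeupler~\cite{Hae19} obtained summaries of size $O(k\log\frac nk)$. His scheme requires $F'$ to be independent of the sender's randomness, so it does not protect against an adversary who sees the summary. Against such an adversary, Haeupler and independently Cheng, Jin, Li and Wu~\cite{CJLW22} achieved $O(k\log^2\frac nk)$, improving on codes with redundancy roughly $\sqrt\delta\, n$~\cite{GL16}. Cheng et al.\ also gave codes with redundancy $O(k\log n)$, which is of optimal order for $k\le n^{1-\epsilon}$.

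Recent progress on the leading constant concerns a fixed number of edits. After~\cite{GH21,SB21,BWHV26}, Gabrys, Singhvi and Yaakobi~\cite{GSY26} reached redundancy $2k\log n+O_k(1)$ efficiently. En Gad~\cite{EG26} showed that $(2k-1+o(1))\log n$ is possible for fixed $k\ge2$. The general algorithms in this line search through $n^{\Theta(k)}$ error patterns and do not extend to $k=\delta n$. For a constant fraction of substitutions alone, subfield subcodes of algebraic geometry codes attain the leading term~\cite{KT89}.

\section{Our Results}

All logarithms are binary unless written $\ln$. The distance $ED$ counts insertions, deletions and substitutions.

\begin{theorem}\label{thm:codes}
For every sufficiently small constant $\delta>0$, all large $n$ and $k=\lfloor\delta n\rfloor$, there are an encoder $\mathrm{Enc}(X,\sigma)$ and a decoder with the following properties. The encoder maps a message $X\in\{0,1\}^n$ and a seed $\sigma$ of $\Theta_\delta(n)$ bits to a word of length
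\[ n+2k\log\tfrac1\delta+O\big(k(\log\log\tfrac1\delta)^2\big).\]
For every $X$ and all but $O_\delta(1)$ seeds $\sigma$, the decoder outputs $(X,\sigma)$ on every word within edit distance $k$ of $\mathrm{Enc}(X,\sigma)$. Both algorithms are deterministic and run in polynomial time, given a fixed table of $n^{O(1)}$ bits.
\end{theorem}

The words with a non-exceptional seed form a $k$-edit correcting code in the usual zero-error sense, with more than $2^n$ codewords. A random seed encodes any given message into this code with probability $1-2^{-\Omega_\delta(n)}$. Measuring the error fraction against the block length instead of $n$ affects only the lower order term, which gives the rate stated in the abstract.

Theorem~\ref{thm:codes} follows from our document exchange scheme.

\begin{theorem}\label{thm:exchange}
For $\delta,n,k$ as above there are $\gamma=\gamma(\delta)>0$, a summary $S_F$ of $2k\log\frac1\delta+O(k(\log\log\frac1\delta)^2)$ bits, and a recovery algorithm such that the following holds. For all but a $2^{-\gamma n}$ fraction of the files $F\in\{0,1\}^n$, and for every $F'$ with $ED(F,F')\le k$, recovery outputs $F$ given $S_F$ and $F'$. Both algorithms are deterministic and run in polynomial time, given a fixed table of $n^{O(1)}$ bits.
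\end{theorem}

Our algebraic tool is a hash that can be inverted given arbitrary coordinate-wise side information. Its length is about twice the description length of the input under that side information. A \emph{cost function} on a finite set is a map $\ell$ into $\{0,1,2,\dots\}\cup\{\infty\}$ with $\sum_y2^{-\ell(y)}\le1$.

\begin{theorem}\label{thm:soft}
Let $p$ be a large prime, $Q=p^2$, $N$ large in terms of $p$, and $0\le H\le\frac N2\log p$. There is a random function $\hash$ on $\F_Q^N$, with a description of polynomial size and with $2H+O(N\log\log p)$ output bits, such that:
\begin{enumerate}
\item[(a)] With probability $1-2^{-N}$ the following algorithm exists. Given any hash value and any cost functions $\ell_1,\dots,\ell_N$ on $\F_Q$, it lists all $v$ with that hash value and $\sum_i\ell_i(v_i)\le H$.
\item[(b)] For all $v\neq v'$ we have $\Pr[\hash(v)=\hash(v')]\le2^{-2H}$.
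\end{enumerate}
Hashing and listing take polynomial time for fixed $p$.
\end{theorem}

\paragraph{What is not shown}
The table consists of the data of one modular curve together with random bits. Random bits work with probability $1-2^{-\Omega_\delta(n)}$, but we cannot certify a given choice, and we cannot recognize the exceptional seeds or files. In particular we do not settle the question in~\cite{Hae19} of an optimal deterministic summary for \emph{all} files. The running times hide very large functions of $1/\delta$.

\paragraph{Sources of the techniques}
Theorem~\ref{thm:soft} rests on the hidden-derivative interpolation of Brakensiek, Chen, Putterman, Zhang and Zheng~\cite{BCPZZ26}. See also~\cite{Jer26,HKS26}, and~\cite{AG26} for list decoding of algebraic geometry codes to capacity. We carry this method out on a curve, with reliability-dependent multiplicities as in Koetter and Vardy~\cite{KV03}. Our root finding follows the substitution method of Roth and Ruckenstein~\cite{RR00} and the power series approach of Kopparty~\cite{Kop15}. It is pruned by hashing prefixes, in the spirit of Guruswami and Xing~\cite{GX12}. Random coordinate maps as a route to the Gilbert--Varshamov bound go back to Thommesen~\cite{Tho83}. Sending levels of hashes as syndromes is from~\cite{IMS05}, and counting monotone self-matchings is from~\cite{Hae19,CJLW22}.

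\section{Hash Functions and Summary Structure}

\subsection{Intuition for the Summary Structure}

We cut $F$ into cells of constant length. Suppose the receiver knew roughly where each cell lies in $F'$. A cell with $j$ edits could then be described with about $j\log\frac1\delta$ bits, and all cells together with $H\approx k\log\frac1\delta$ bits. This holds however unevenly the edits are spread. Theorem~\ref{thm:soft} then gives a list of candidates from $2H$ bits. The same $2H$ bits separate $F$ from the roughly $2^{2H}$ strings within distance $2k$. So a single hash pays for both efficient decoding and uniqueness.

This leaves only $o(k\log\frac1\delta)$ bits for locating the cells. That is too little to find the edits, and the adversary can destroy any small set of landmarks. We therefore send a random linear projection of the sets of short substrings of the cells. The projection has $O(k)$ bits, and each edit moves it only slightly. A convex program then locates all cells except a set of total length $k\log^{O(1)}\frac1\delta$.

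The unlocated cells are still too long to be treated as erasures. We thus apply the main hash to short \emph{colors} of the cells, which makes an unlocated cell cheap. A few further levels of longer colors then repair the cells that are still wrong.

\subsection{String Notation and Parameters}

We write $w[i,j]$ for the substring of $w$ from position $i$ to position $j$. We use the standard fact that deleting the last symbol of both strings, or the first symbol of both, does not increase their edit distance~\cite{Ukk85}. Constants in $O(\cdot)$ are absolute unless subscripted. Set
\[
\lambda=\lceil\log\tfrac1\delta\rceil,\quad R=2^{5\lambda},\quad N=n/R,\quad q=13\lambda,\quad T=\lceil k/R\rceil,\quad m=\lceil k/\lambda\rceil .
\]
We may assume that $R$ divides $n$. Otherwise the summary contains the last $n\bmod R$ bits of $F$, and the receiver drops as many symbols from $F'$. The \emph{cells} of $F$ are $F_c=F[(c-1)R+1,cR]$ for $c\in[N]$.

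A \emph{parse} of a string $w$ is a sequence $a$ of cuts $0=a_0\le a_1\le\dots\le a_N=|w|$. Its $c$-th \emph{piece} is $w^a_c=w[a_{c-1}+1,a_c]$, which may be empty.

\begin{lemma}\label{lem:ball}
For every binary string $w$ and $0<\theta\le\frac14$ we have $\sum_z\theta^{ED(z,w)}\le e^{6\theta(|w|+1)}$, where $z$ ranges over all binary strings. Hence at most $\theta^{-j}e^{6\theta(|w|+1)}$ strings are within distance $j$ of $w$.
\end{lemma}
\begin{proof}
Give an edit script with $j$ operations the weight $\theta^j$. Each symbol of $w$ is kept, deleted or flipped, and each of the $|w|+1$ gaps receives some string. The total weight is $(1+2\theta)^{|w|}(1-2\theta)^{-|w|-1}\le e^{6\theta(|w|+1)}$.
\end{proof}

\subsection{Hash Functions}\label{sec:hashes}

\paragraph{The gram sketch}
Let $\phi(w)\in\{0,1\}^{2^q}$ be the indicator vector of the set of length-$q$ substrings of $w$, called its \emph{grams}. One edit changes at most $2q$ entries of $\phi(w)$. For a parse $a$ let $\Phi(w,a)=(\phi(w^a_c))_{c\in[N]}$, and let $\Phi(F)=(\phi(F_c))_{c\in[N]}$. Note that $\|\Phi(w,a)\|^2\le|w|$, where $\|\cdot\|$ is the Euclidean norm.

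Let $A$ be an $m\times N2^q$ matrix of independent uniform signs. Write $\ip uv_A=\ip{Au}{Av}/m$ and $\|u\|_A^2=\ip uu_A$. Bernstein's inequality for subexponential variables (see~\cite{Ver18}) gives, for every fixed $u$ and $\eta>0$,
\begin{equation}\label{eq:jl}
\Pr\big[\,\big|\|u\|_A^2-\|u\|^2\big|>\eta\|u\|^2\,\big]\le2\exp\big(-\Omega(m\min\{\eta,\eta^2\})\big).
\end{equation}

\paragraph{Colors}
Let $r_i=2^i\lceil R/\lambda^5\rceil$, and let $I=O(\log\lambda)$ be the first index with $r_I>R/16$. For $i<I$ put $h_i=12r_i\lceil\log\lambda\rceil$ and choose independent uniformly random functions $\chi_{i,c}:\{0,1\}^R\to\{0,1\}^{h_i}$ for $c\in[N]$. On the last level, $h_I=R$ and $\chi_{I,c}$ is the identity. The level-$i$ color vector of $F$ is $\chi_i(F)=(\chi_{i,c}(F_c))_{c\in[N]}$.

Fix a prime $p$ with $2^{h_0/2}\le p\le2^{h_0/2+2}$, let $Q=p^2$, and identify $\{0,1\}^{h_0}$ with a subset of $\F_Q$.

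\paragraph{Algebraic geometry codes}
For primes $\ell\ne p$, the modular curve $X_0(\ell)$ over $\F_Q$ has genus $\ell/12+O(1)$ and at least $(p-1)(\ell+1)/12$ rational points~\cite{Iha81,TVZ82}. Taking $\ell\in[13N/p,23N/p]$ gives a curve of genus $1\le g\le2N/p$ with at least $N+2g$ rational points.

Fix a nonzero regular differential $\omega$, and let $K$ be its divisor, which is effective of degree $2g-2$. Fix distinct rational points $P_\infty,P_0,P_1,\dots,P_N$ outside $K$. For $0\le\kappa<N$ let
\[C_\kappa=\{(f(P_1),\dots,f(P_N)):f\in L(\kappa P_\infty)\}.\]
This code has distance at least $N-\kappa$, and its syndromes consist of at most $N-\kappa+g$ symbols. The basic algorithm of~\cite{SV90} corrects $\lfloor(N-\kappa-g-1)/2\rfloor$ errors. So for $2e+g+1\le N$, a syndrome of $2e+2g+1$ symbols determines a word efficiently from any version of it with at most $e$ errors.

The table stores bases of the spaces $L(jP_\infty)$ for $j=O_p(N)$. It also stores the expansions of these bases and of $\omega$ at $P_0,\dots,P_N$, to $O_p(N)$ terms. These data suffice for all our computations on the curve. The rest of the table is $A$, the colors, and the description of $\hash$.

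\subsection{Summary Structure and Construction}

Let $H=k\lambda+C_0k$, where $C_0\ge6$ is an absolute constant fixed in Lemma~\ref{lem:cost}. Theorem~\ref{thm:soft} applies, because $\frac N2\log p\ge n/(4\lambda^5)\ge H$. The summary $S_F$ has three parts.
\begin{itemize}
\item The vector $s$ obtained by rounding each entry of $A\Phi(F)$ to the nearest multiple of $\lceil\sqrt k\rceil$. If $\|\Phi(F)\|_A^2>2n$ we use $s=0$ instead.
\item The value $\hash(\chi_0(F))$.
\item For each $i<I$, syndromes that correct $\lceil3k/r_i\rceil$ wrong entries of $\chi_{i+1}(F)$. For this we split each color into chunks of $h_0$ bits and treat each chunk position as a word in $\F_Q^N$.
\end{itemize}

The integer vector $s/\lceil\sqrt k\rceil$ has $m$ entries with mean square $O(1/\delta)$. It can therefore be written with $O(m\lambda)=O(k)$ bits. The second part has $2H+O(N\log R)=2k\lambda+O(k)$ bits. Since $g\le k/R$ and $h_{i+1}=O(r_i\log\lambda)$, each level of the third part takes $O(k\log\lambda)$ bits. Altogether
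\begin{equation}\label{eq:size}
|S_F|=2k\lambda+O(k\log^2\lambda).
\end{equation}

\section{Recovery Algorithm}

Algorithm~\ref{alg} gives the outline. We first isolate the properties of $F$ that it needs. None of them mentions $F'$, which is why recovery succeeds for all $F'$ simultaneously. We then describe and analyze the steps in order.

\begin{algorithm}[htb]
\caption{Recovery from $S_F$ and $F'$}\label{alg}
\begin{algorithmic}[1]
\State Find a distribution $\mu$ on parses $a$ of $F'$ that minimizes $\|s-A\,\E_{a\sim\mu}\Phi(F',a)\|$.
\State Turn $\mu$ into cost functions $\ell_1,\dots,\ell_N$ for the level-$0$ colors.
\State List all $v$ with the transmitted hash value and $\sum_c\ell_c(v_c)\le H$.
\For{each listed $v$}
\State Starting from $v$, compute colors of levels $1,\dots,I$. The last level is a file $\hat F$.
\State If $\chi_0(\hat F)=v$ and $ED(\hat F,F')\le k$, output $\hat F$ and stop.
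\EndFor
\end{algorithmic}
\end{algorithm}

\subsection{Parses and Good Files}

\begin{lemma}\label{lem:transfer}
Let $ED(F,F')\le k$. There are a parse $a^*$ of $F'$ and a map $a\mapsto\tilde a$ from parses of $F'$ to parses of $F$ such that
\[\sum_cED(F_c,F'^{\,a^*}_c)\le k\qquad\text{and}\qquad\sum_cED(F^{\tilde a}_c,F'^{\,a}_c)\le k\ \text{ for all }a.\]
Moreover, if the intervals $[a_{c-1},a_c]$ and $[a^*_{c-1},a^*_c]$ are disjoint, then piece $c$ of $\tilde a$ contains no position of cell $c$.
\end{lemma}
\begin{proof}
View an optimal alignment as a monotone lattice path from $(0,0)$ to $(n,|F'|)$. Choose a path point $(cR,a^*_c)$ for each $c$, and a path point $(\psi(j),j)$ for each $0\le j\le|F'|$. In both cases use the endpoints of the path as the first and last choice. Put $\tilde a_c=\psi(a_c)$. Cutting the path at the chosen points proves the two bounds. By monotonicity, $a_c<a^*_{c-1}$ implies $\tilde a_c\le(c-1)R$, and $a_{c-1}>a^*_c$ implies $\tilde a_{c-1}\ge cR$.
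\end{proof}

We say that $a$ \emph{hits} $c$ if the two intervals in the lemma intersect. For $Z\subseteq[N]$, let $u_Z$ be $\Phi(F)$ with the blocks outside $Z$ set to zero.

\begin{definition}\label{def:good}
The file $F$ is \emph{good} for a table if the following hold, where $b$ ranges over all parses of $F$.
\begin{enumerate}
\item[(G1)] Fewer than $T$ cells have $\|\phi(F_c)\|^2<R/2$.
\item[(G2)] For each $b$, there are fewer than $T$ indices $c$ for which $F^b_c$ contains no position of cell $c$ and yet shares a gram with $F_c$.
\item[(G3)] For all $Z$ and $b$ we have $\|u_Z\|_A^2\le\|u_Z\|^2+k$ and $|\ip{u_Z}{\Phi(F,b)}_A-\ip{u_Z}{\Phi(F,b)}|\le k$.
\item[(G4)] Every vector $u$ with entries in $\{0,\pm1\}$ and at most $2qk$ nonzero entries has $\|u\|_A\le\beta$. Here $\beta=C_1\lambda^2\sqrt k$ for an absolute constant $C_1\ge1$.
\item[(G5)] For each $b$ and $i<I$, there are fewer than $T$ indices $c$ for which some $z\ne F_c$ satisfies $\chi_{i,c}(z)=\chi_{i,c}(F_c)$ and $ED(z,F^b_c)\le2r_i$.
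\item[(G6)] No $\hat F\in\{0,1\}^n$ with $ED(F,\hat F)\le2k$ has $\chi_0(\hat F)\ne\chi_0(F)$ and $\hash(\chi_0(\hat F))=\hash(\chi_0(F))$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:good}
A uniformly random file is good for a random table with probability $1-2^{-\Omega_\delta(n)}$.
\end{lemma}
\begin{proof}
We use $N/T\le2^{\lambda+1}$ and $n/T\le2^{6\lambda+1}$.

(G1) A cell without a repeated gram has $\|\phi(F_c)\|^2=R-q+1\ge R/2$. A cell has a repeated gram with probability at most $R^22^{-q}=2^{-3\lambda}$, independently of the other cells. So the failure probability is at most $\binom NT2^{-3\lambda T}\le2^{-T}$.

(G2) A violation gives positions $i_1<\dots<i_T$ and $j_1<\dots<j_T$ such that the grams at $i_t$ and $j_t$ are equal and $i_t\neq j_t$. Within each of the two sequences the grams do not overlap. The map $i_t+l\mapsto j_t+l$, for $0\le l<q$, is thus strictly increasing and has no fixed point. Its graph is a union of paths, so the $qT$ bit equalities are independent. The failure probability is at most $\binom nT^22^{-qT}\le2^{(5-\lambda)T}$.

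(G3) Apply~\eqref{eq:jl} with $\eta=\delta/4$ to the vectors $u_Z$ and $u_Z\pm\Phi(F,b)$. By polarization all errors are at most $\eta n\le k$. There are $2^{O(N\lambda)}$ such vectors. The union bound succeeds because $N\lambda\le\delta^5\lambda n$, while $m\eta^2=\Omega(\delta^3n/\lambda)$.

(G4) There are $2^{O(k\lambda^2)}$ such vectors. Apply~\eqref{eq:jl} with $\eta$ a large constant times $\lambda^3$. This gives $\|u\|_A^2\le(1+\eta)2qk=O(k\lambda^4)$ for all of them.

(G5) Fix $c$ and a piece. Strings of length $R$ can be within $2r_i$ of the piece only if its length is at most $2R$. By Lemma~\ref{lem:ball} with $\theta=2r_i/R\in[\lambda^{-5},\frac18]$, there are at most $2^{10r_i\log\lambda+40r_i}$ such strings. So a suitable $z$ exists with probability at most $2^{-r_i}$, independently for different $c$. There are at most $\binom NT\binom{n+2T}{2T}=2^{O(\lambda T)}$ ways to choose $T$ indices and the endpoints of their pieces. As $r_i\gg\lambda$, the failure probability on each level is at most $2^{-T}$.

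(G6) By Lemma~\ref{lem:ball} with $\theta=2^{-\lambda}$, there are at most $2^{2k\lambda+10k}$ candidates $\hat F$. By Theorem~\ref{thm:soft}(b), each is a violation with probability at most $2^{-2H}\le2^{-2k\lambda-12k}$.
\end{proof}

For the rest of this section $F$ is good and $ED(F,F')\le k$.

\subsection{Locating the Cells}

Parses of $F'$ are the source-to-sink paths of a layered graph. Its vertices are the pairs $(c,j)$, and it has an edge from $(c-1,j)$ to $(c,j')$ whenever $j\le j'$. Every distribution on parses gives a unit flow, and every unit flow arises in this way. The vector $\E\,\Phi(F',a)$ is a linear function of the flow. Step~1 is therefore a convex quadratic program with rational data, which can be solved in polynomial time~\cite{KTK80}. We will need only the edge flows of $\mu$.

\begin{lemma}\label{lem:locate}
Let $Z$ be the set of $c$ with $\Pr_{a\sim\mu}[a\text{ hits }c]<\frac12$. Then $|Z|R=O(k\lambda^4)$.
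\end{lemma}
\begin{proof}
Lemma~\ref{lem:transfer} and (G4) give
\[\|\Phi(F',a^*)-\Phi(F)\|_A\le\beta\qquad\text{and}\qquad\|\Phi(F',a)-\Phi(F,\tilde a)\|_A\le\beta\ \text{ for all }a.\]
By (G3) with all cells, $s$ is the rounded sketch, so $\|s-A\Phi(F)\|\le\beta\sqrt m$. The point mass on $a^*$ thus has objective value at most $2\beta\sqrt m$, and so does $\mu$. By the triangle inequality, the vector
\[\Gamma=\Phi(F)-\E_{a\sim\mu}\Phi(F,\tilde a)\]
satisfies $\|\Gamma\|_A\le4\beta$. Now (G3), linearity and Cauchy--Schwarz give
\[\ip{u_Z}{\Gamma}\le\ip{u_Z}{\Gamma}_A+2k\le4\beta\sqrt{|Z|R+k}+2k .\]

For a lower bound, fix $a$ and consider the term $\ip{\phi(F_c)}{\phi(F_c)-\phi(F^{\tilde a}_c)}$. It is never negative, because the vectors have entries in $\{0,1\}$. By Lemma~\ref{lem:transfer}, (G1) and (G2), it is at least $R/2$ for all but $2T$ of the indices that $a$ does not hit. In expectation $a$ fails to hit at least $|Z|/2$ indices of $Z$. Hence
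\[\ip{u_Z}{\Gamma}\ge(|Z|/2-2T)R/2\ge|Z|R/4-2k.\]
The two bounds together give $|Z|R=O(\beta^2)$.
\end{proof}

\subsection{From Locations to Costs}

For each $c$ we define a random experiment that guesses the level-$0$ color of cell $c$. With probability $\frac12$ it outputs a uniform element of $\{0,1\}^{h_0}$. Otherwise it proceeds as follows.
\begin{enumerate}
\item Draw $a\sim\mu$ and a uniform integer $e\in[a_{c-1},a_c]$.
\item Draw $l,l'\ge0$ independently, with $\Pr[l=j]=\Pr[l'=j]=\frac1{(j+1)(j+2)}$. Let $w=F'[e-l+1,e+l']$. If this range leaves $F'$, output nothing.
\item Draw $z\in\{0,1\}^R$ with probability proportional to $2^{-\lambda ED(z,w)}$, and output $\chi_{0,c}(z)$.
\end{enumerate}
Let $\pi_c(y)$ be the probability of output $y$, and set $\ell_c(y)=\lceil\log(1/\pi_c(y))\rceil$. This is a cost function. It is computable in polynomial time because $R$ is a constant.

\begin{lemma}\label{lem:cost}
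For a suitable absolute constant $C_0$, we have $\sum_c\ell_c(\chi_{0,c}(F_c))\le k\lambda+C_0k=H$.
\end{lemma}
\begin{proof}
Each cell costs at most $h_0+1$. By Lemma~\ref{lem:locate}, the cells in $Z$ therefore cost $O(k\lambda^4\cdot\lambda^{-5}\log\lambda)=O(k)$ in total.

Let $c\notin Z$. Write $w^*=F'^{\,a^*}_c$, $L_c^*=|w^*|$, $j_c=ED(F_c,w^*)$ and $L_c=\E_{a\sim\mu}[a_c-a_{c-1}]$. By Markov's inequality, with probability at least $\frac14$ the parse $a$ hits $c$ and has $a_c-a_{c-1}\le4L_c$. In that case $e\in[a^*_{c-1},a^*_c]$ with probability at least $1/(4L_c+1)$. Given this, $w=w^*$ with probability at least $(L^*_c+2)^{-4}$. Given $w=w^*$, Lemma~\ref{lem:ball} shows that $z=F_c$ with probability at least $2^{-\lambda j_c}e^{-6\delta(L^*_c+1)}$. So the cell costs at most
\[\lambda j_c+9\delta(L_c^*+1)+O\big(\log(L_c+L_c^*+2)\big).\]
We have $\sum_cj_c\le k$ and $\sum_cL_c=\sum_cL_c^*=|F'|\le2n$. By concavity of the logarithm, these costs sum to at most $k\lambda+O(k)+O(N\log R)=k\lambda+O(k)$.
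\end{proof}

\subsection{Level-wise Refinement}

\begin{lemma}\label{lem:refine}
For $i<I$, one can compute $\chi_{i+1}(F)$ from $\chi_i(F)$, $F'$ and $S_F$ in polynomial time.
\end{lemma}
\begin{proof}
For a cell $c$ and a substring $w$ of $F'$, let $z_c(w)$ be a string closest to $w$ among those with $\chi_{i,c}$-color equal to that of $F_c$. Give $w$ the penalty $\min\{r_i,ED(z_c(w),w)\}$. A shortest path computation finds a parse $a$ of $F'$ with minimum total penalty. This minimum is at most $k$, as $a^*$ shows. We guess $z_c=z_c(F'^{\,a}_c)$ for cell $c$.

At most $k/r_i$ cells have penalty $r_i$. At most $k/r_i$ cells have $ED(F^{\tilde a}_c,F'^{\,a}_c)\ge r_i$. Every other cell has $ED(z_c,F^{\tilde a}_c)\le2r_i$, so by (G5) fewer than $T\le k/r_i$ of them are guessed wrongly. Thus $(\chi_{i+1,c}(z_c))_c$ differs from $\chi_{i+1}(F)$ in at most $3k/r_i$ entries. The syndromes in $S_F$ correct these.
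\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exchange}]
By Lemma~\ref{lem:good} and Markov's inequality, there is $\gamma\in(0,\delta]$ such that a random table has the following two properties with probability $1-2^{-\Omega_\delta(n)}$. All but a $2^{-\gamma n}$ fraction of files are good, and Theorem~\ref{thm:soft}(a) holds. Fix such a table. The summary size is given by~\eqref{eq:size}.

Let $F$ be good and $ED(F,F')\le k$. By Lemma~\ref{lem:cost}, the list contains $\chi_0(F)$. Step~5 applies the procedure of Lemma~\ref{lem:refine} $I$ times and drops a candidate if any operation fails. For $v=\chi_0(F)$ it produces $F$, which passes the test in Step~6.

Conversely, suppose $\hat F$ passes the test for a listed $v$. Then $ED(F,\hat F)\le2k$, and $\chi_0(\hat F)=v$ has the transmitted hash value. By (G6) we get $v=\chi_0(F)$, and therefore $\hat F=F$.
\end{proof}

\section{Soft Decoding and the Proof of Theorem~\ref{thm:soft}}

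We use the curve from Section~\ref{sec:hashes}, which exists for every large prime $p$ and all large $N$. Put
\[d=\Big\lfloor\frac p{\log p}\Big\rfloor,\qquad\nu=\Big\lceil\frac{H+13N}{\log d}\Big\rceil,\qquad\kappa=N-\nu .\]
Then $0\le\kappa<N$, $d<p$ and $4gd\le N$. Here $d$ is the number of derivatives we use. The genus limits it to about $\sqrt Q$, and this is the source of the factor $2$ in the hash length.

\subsection{The Hash Function}

Fix a uniformizer $t$ at $P_0$. A function in $L(\kappa P_\infty)$ is determined by the first $N$ coefficients of its expansion in $t$. We call an initial segment of such a coefficient sequence a \emph{prefix}.

Choose independent uniform multipliers $\rho_1,\dots,\rho_N\in\F_Q^*$. Also choose a random function $\mathfrak h$ from prefixes of length at most $N+p$ to $\F_Q^{d+1}$, with uniform values that are $O_p(N)$-wise independent. The constant is fixed in Lemma~\ref{lem:search}. Such a function has a description of polynomial size.

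For each syndrome of $C_\kappa$ fix a coset representative, computed by linear algebra. To hash $v$, write
\[(\rho_iv_i)_i=v^0+(f(P_i))_i,\]
where $v^0$ is the representative and $f\in L(\kappa P_\infty)$. Then $\hash(v)$ consists of the syndrome and of the \emph{tags} $\mathfrak h(f\bmod t^{jp})$ for $1\le j\le\lceil N/p\rceil$.

The tags take $O(N)$ bits. The syndrome takes
\[(\nu+g)\cdot2\log p=2H\,\frac{\log p}{\log d}+O(N)=2H+O(N\log\log p)\]
bits.

For part (b), a collision requires $(\rho_i(v_i-v_i'))_i\in C_\kappa$. This is impossible if $v$ and $v'$ differ in fewer than $\nu$ places. Otherwise, fix all multipliers except those in $\nu-1$ of these places. At most one choice of the remaining ones gives a codeword. The probability is thus at most $(Q-1)^{-(\nu-1)}\le d^{-2(\nu-1)}\le2^{-2H}$.

For part (a), the known multipliers and representative only permute the symbols in each coordinate. So it suffices to find all $f\in L(\kappa P_\infty)$ that have the given tags and satisfy $\sum_i\ell_i(f(P_i))\le H$. Call a function with the latter property \emph{cheap}.

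\subsection{Interpolation}

Let $D$ be the derivation $Df=\mathrm df/\omega$. It raises the pole order by at most $1$ at $P_\infty$. At a point of multiplicity $e\ge1$ in $K$ it raises the pole order by at most $e+1\le2e$. It creates no other poles. Hence $D^jf\in L(\kappa P_\infty+j\Delta)$ for $f\in L(\kappa P_\infty)$, where $\Delta=P_\infty+2K$ has degree at most $4g$.

\begin{lemma}\label{lem:interp}
One can compute in polynomial time a nonzero polynomial $\Psi(Y_0,\dots,Y_d)$ of degree $O_p(1)$, with coefficients in $L(\Lambda P_\infty)$ for some $\Lambda=O_p(N)$, such that $\Psi(f,Df,\dots,D^df)=0$ for all cheap $f$.
\end{lemma}
\begin{proof}
\emph{Unknowns.} For an exponent vector $\mathbf e=(e_1,\dots,e_d)$ write $|\mathbf e|=\sum_je_j$ and $\wt(\mathbf e)=\sum_jje_j$. Let $U(x)$ be the number of vectors of weight at most $x$. These are the lattice points of a dilated simplex. As $x\to\infty$, we therefore have $U(x)\sim x^d/(d!)^2$, and the average of $e_j$ over these vectors is asymptotic to $x/(j(d+1))$.

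Choose an integer $w\ge d$ that is large in terms of $d$, and put $W=wd$ and $U=U(W)$. Then the average of $|\mathbf e|$ over vectors of weight at most $W$ is at most $w(\ln d+2)$. Moreover
\begin{equation}\label{eq:growth}
U(W+r)\le2(1+r/W)^d\,U\le2e^{r/w}U\qquad\text{for all }r\ge0 .
\end{equation}
Let $\Lambda=\lceil\kappa w(\ln d+3)\rceil+g+wN$. We look for
\[\Psi=\sum_{0\le b<w}\ \sum_{\wt(\mathbf e)\le W}\alpha_{b,\mathbf e}\,Y_0^bY_1^{e_1}\cdots Y_d^{e_d},\qquad\alpha_{b,\mathbf e}\in L\big((\Lambda-\kappa(b+|\mathbf e|))P_\infty\big).\]
By Riemann's inequality, the number of unknowns over $\F_Q$ is at least
\[Uw\big(\Lambda-g-\kappa w(\ln d+3)\big)\ge Uw^2N.\]
For every $f\in L(\kappa P_\infty)$, the function $\Psi[f]=\Psi(f,Df,\dots,D^df)$ lies in $L(\Lambda P_\infty+W\Delta)$. This divisor has degree at most
\begin{equation}\label{eq:degree}
\Lambda+4gwd\le w(\kappa\ln d+6N).
\end{equation}

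\emph{Constraints.} Fix a point $P_i$ with $1\le i\le N$ and a symbol $y$. Since $\omega$ does not vanish at $P_i$ and $d<p$, integrating its first $d$ terms gives a uniformizer $z$ with $Dz=1+O(z^d)$. Suppose $f(P_i)=y$, and put
\[E_f=f-y+\sum_{j=1}^d\frac{(-z)^j}{j!}D^jf .\]
Applying $D$, the sum telescopes up to terms divisible by $z^d$, so $DE_f=O(z^d)$. Together with $E_f(P_i)=0$ and $d<p$, this gives $E_f=O(z^{d+1})$.

Expand the coefficients of $\Psi$ in $z$, and substitute
\[Y_0=y+E-\sum_{j=1}^d\frac{(-z)^j}{j!}Y_j\]
with a new variable $E$. Each factor $Y_j$ introduced in this way comes with $z^j$. So every resulting monomial $z^rE^bY_1^{e_1}\cdots Y_d^{e_d}$ has $\wt(\mathbf e)\le W+r$. Set
\[M=M_i(y)=\max\big\{0,\ \lfloor w\ln(d\,2^{-\ell_i(y)}/8)\rfloor\big\},\]
and require that the coefficients of all monomials with $r+(d+1)b<M$ vanish. These are linear conditions on $\Psi$. They force $\Psi[f]$ to vanish to order at least $M$ at $P_i$ whenever $f(P_i)=y$.

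If $M=0$ there are no conditions. Otherwise put $x=M-r$. By~\eqref{eq:growth} the number of conditions is at most
\[
2Ue^{M/w}\sum_{x\ge1}\Big(\frac xd+1\Big)e^{-x/w}\le2Ue^{M/w}\Big(\frac{w^2}d+w\Big)\le\frac{4Uw^2e^{M/w}}d\le\frac{Uw^2}2\,2^{-\ell_i(y)} .
\]
Summing over $y$ and $i$ gives at most $Uw^2N/2$ conditions. This is fewer than the number of unknowns, so linear algebra yields a nonzero solution $\Psi$.

\emph{Vanishing.} For a cheap $f$, the number of zeros of $\Psi[f]$, counted with multiplicity, is at least
\[\sum_iM_i(f(P_i))\ge w(N\ln d-H\ln2-3N).\]
By the choice of $\nu$ we have $(N-\kappa)\ln d>H\ln2+9N$. So this count exceeds~\eqref{eq:degree}, and $\Psi[f]=0$.
\end{proof}

\subsection{Root Finding}

The differential equation can have exponentially many solutions. We show that the tree of their prefixes branches so little that the tags prune it to linear size.

Expand everything at $P_0$, and let $\partial=t\frac{\mathrm d}{\mathrm dt}$. Then $D$ is a unit times $t^{-1}\partial$. So $(D^jf)_{j\le d}$ is obtained from $(\partial^jf)_{j\le d}$ by an invertible triangular matrix over $\F_Q((t))$. The equation becomes $\Psi'(f,\partial f,\dots,\partial^df)=0$ for a nonzero $\Psi'$ of degree $O_p(1)$.

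For a prefix $a=\sum_{i<j}a_it^i$ of length $j$, let $\Psi_a(Y)$ be
\[\Psi'(a+t^jY_0,\ \partial a+t^jY_1,\ \dots,\ \partial^da+t^jY_d),\]
multiplied by the power of $t$ that makes the least valuation of its coefficients zero. Let $\bar\Psi_a\in\F_Q[Y]$ be its reduction modulo $t$. We call the degree of $\bar\Psi_a$ the \emph{height} of $a$.

If $a$ is a prefix of a solution $f$, then the power series $t^{-j}\partial^l(f-a)$, for $0\le l\le d$, form a root of $\Psi_a$. So $\bar\Psi_a$ has a root, and $a$ has positive height.

\begin{lemma}\label{lem:branch}
Extending a prefix never increases its height. Among the $Q^p$ extensions of a prefix of positive height by $p$ coefficients, at most $Q^d$ have the same height.
\end{lemma}
\begin{proof}
Let $a$ have length $j$ and height $h$, and let $G$ be the homogeneous part of degree $h$ of $\bar\Psi_a$. Put $v_j=(1,j,\dots,j^d)\in\F_p^{d+1}$. For $a'=a+\alpha t^j$ we have
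\[\Psi_{a'}(Y)=t^{-e}\,\Psi_a(\alpha v_j+tY)\]
for some $e\ge0$. Let $h'$ be the least degree of a monomial of $\bar\Psi_a(\alpha v_j+Y)$. Then $e\le h'\le h$. Only monomials of degree at most $e$ survive in $\bar\Psi_{a'}$. Hence the height of $a'$ is at most $h$.

If the height equals $h$, then $e=h'=h$. This means that $\bar\Psi_a(\alpha v_j+Y)=G(Y)$, and that $\bar\Psi_{a'}$ again has top part $G$. So $G$ stays fixed for as long as the height does.

Now let $h>0$, and suppose two values $\alpha\neq\alpha'$ both preserve the height. Then $G$ is invariant under translation by $(\alpha-\alpha')v_j$. Being homogeneous, it is then invariant under translation by every multiple of $v_j$ over the algebraic closure. The directions with this property form a subspace, which is proper because $G$ is not constant. Any $d+1$ vectors $v_j$ with distinct $j\bmod p$ are linearly independent. So the subspace contains $v_j$ for at most $d$ residues $j$. In the other $p-d$ or more steps, at most one coefficient preserves the height.
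\end{proof}

The search keeps a queue of prefixes, starting with the empty one. To process a prefix of length less than $N$, it generates all $Q^p$ extensions by $p$ coefficients. It enqueues those that have positive height and the correct tag. Every cheap $f$ with the given tags has all its prefixes of length $jp$, $j\le\lceil N/p\rceil$, enqueued.

Each prefix of length at least $N$ determines at most one $f\in L(\kappa P_\infty)$, whose cost and tags we check directly. The initial normalization of $\Psi'$ involves a power $t^{O_p(N)}$, and each later step divides by $t^{O_p(1)}$. So precision $O_p(N)$ suffices throughout. The next lemma completes the proof of Theorem~\ref{thm:soft}.

\begin{lemma}\label{lem:search}
With probability $1-2^{-N}$ over $\mathfrak h$, the search processes $O_p(N)$ prefixes for every $\Psi$ of the form in Lemma~\ref{lem:interp} and every sequence of tags.
\end{lemma}
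\begin{proof}
Fix $\Psi$ and the tags, and first let $\mathfrak h$ be fully random. Put $B=4Q^p$, and give a queued prefix of height $h$ the weight $B^h$. Processing it removes this weight. Each extension has the correct tag with probability $Q^{-d-1}$, independently of the past. By Lemma~\ref{lem:branch}, the expected weight added is at most
\[Q^d\,Q^{-d-1}B^h+Q^pB^{h-1}\le B^h/2 .\]
So the total weight starts at $O_p(1)$, changes by $O_p(1)$ per step, and drops by at least $\frac12$ per step in expectation. By Azuma's inequality, the search lasts $S$ steps with probability $2^{-\Omega_p(S)}$, once $S$ exceeds a constant.

There are $2^{O_p(N)}$ choices of $\Psi$ and tags. A union bound therefore succeeds with $S=O_p(N)$. The first $S$ steps query at most $SQ^p$ distinct values of $\mathfrak h$, so $SQ^p$-wise independence gives the same probabilities.
\end{proof}

\section{New Error Correcting Codes and the Proof of Theorem~\ref{thm:codes}}

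Two things remain. We must make every message look like a good file, and we must protect the summary. For the second task we use the following result of~\cite{Hae19,CJLW22}. For $k<n'$, strings of $n'$ bits can be encoded with $O(k\log^2\frac{n'}k+k)$ redundant bits so that $k$ edits are corrected. Encoding and decoding are deterministic and take polynomial time.

\begin{proof}[Proof of Theorem~\ref{thm:codes}]
Fix a table as in Theorem~\ref{thm:exchange}, with $\gamma\le\delta$. Seeds have $\lfloor\gamma n/2\rfloor$ bits and are viewed as elements of $\F_{2^n}$. Let $\tau=\lceil4/\gamma\rceil$, and let $G$ be a random polynomial of degree less than $\tau$ over $\F_{2^n}$. Call $\sigma$ \emph{exceptional} for $X$ if the file $X\oplus G(\sigma)$ is not good.

The values of $G$ are uniform and $\tau$-wise independent. So a fixed $X$ has $\tau$ or more exceptional seeds with probability at most $(2^{\gamma n/2}2^{-\gamma n})^\tau\le2^{-2n}$. With probability $1-2^{-n}$, every message therefore has fewer than $\tau$ exceptional seeds. Add such a $G$ to the table.

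To encode, let $F=X\oplus G(\sigma)$. The pair $(\sigma,S_F)$ has $\Theta(k\lambda)$ bits. Protect it against $k$ edits with the code cited above, which adds $O(k\log^2\lambda)$ bits. Call the result $V$, and output $F$ followed by $V$. By~\eqref{eq:size}, the length is as claimed.

To decode, note that deleting the first $n$ symbols of the received word leaves a string within distance $k$ of $V$. From it we recover $\sigma$ and $S_F$. Likewise, deleting the last $|V|$ symbols leaves a string $F'$ with $ED(F,F')\le k$. If $\sigma$ is not exceptional, Algorithm~\ref{alg} returns $F$, and $X=F\oplus G(\sigma)$.
\end{proof}

It remains open whether the same redundancy can be reached with a deterministic encoder that never fails, or with a summary that works for every file. Another open problem is to reach it in polynomial time when $k/n$ tends to zero quickly.

\end{document}
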